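\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\vac}{\mathbf{v}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\DeclareMathOperator{\Res}{Res}

\title{Almost Duality of Frobenius Manifolds in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Dubrovin's almost duality to all genera. For any semisimple Frobenius manifold, with flat or non-flat unity, we show that the almost dual has exactly one Givental quantization with the same free energies on the jet space, and we give its $R$-matrix in closed form. For an arbitrary smooth projective variety we show that the corresponding identity of descendant potentials is equivalent to the Virasoro conjecture, and we relate it to a local Calabi--Yau variety. We give two examples. The Gromov--Witten potential of an orbifold curve $C$ becomes that of $T^*C\times\C$ after a linear change of variables. The non-toric Calabi--Yau threefolds built from the resolutions of the $D$ and $E$ singularities are governed in all genera by the hierarchies of the extended affine Weyl groups.
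\end{abstract}

\noindent\textbf{Keywords:} Almost duality; Generalized Frobenius manifold; Vacuum; Virasoro constraints; Local Calabi--Yau variety

\section{Introduction}

A Frobenius manifold \cite{Du96} encodes the genus zero part of a 2D topological field theory. When it is semisimple it also determines the higher genus part. Dubrovin and Zhang \cite{DZ} constructed free energies $F_g$ on its jet space, which deform its Principal Hierarchy into a dispersive integrable hierarchy. Givental \cite{Gi1,Gi2} gave a formula for the same free energies in terms of an $R$-matrix, and Teleman \cite{Te} proved that formulae of this kind describe all semisimple cohomological field theories. The Euler vector field $E$ is essential here. Without it, the $R$-matrix of an $n$-dimensional manifold is fixed only up to $n$ sequences of constants.

In \cite{Du04} Dubrovin found a second solution of the WDVV equations on every Frobenius manifold. Away from the discriminant one replaces the flat metric by the intersection form, and the product $a\cdot b$ by $E^{-1}\cdot a\cdot b$. The result is called the almost dual. Examples include the logarithmic prepotentials of Coxeter groups \cite{Du04}, and the equivariant quantum cohomology of the resolved conifold \cite{BCR} and of the ADE resolutions \cite{BMS}.

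In this paper we ask whether almost duality persists in higher genus: does the almost dual carry a higher genus theory with the same free energies as the original manifold? There are two difficulties. The unity of the almost dual is $E$, which is not flat unless the charge equals $1$, so the spatial variable is not a time of its Principal Hierarchy. Moreover $E$ no longer serves as an Euler vector field, so it does not select an $R$-matrix.

To our knowledge the answer was known only in special cases. For the point it is the relation between the Witten--Kontsevich tau function and special cubic Hodge integrals, due to Alexandrov \cite{Al} and to Yang and Zagier \cite{YZ}. For $\PP^1$, relations with the resolved conifold were conjectured by Liu, Yang, Zhang and Zhou \cite{LYZZ}, and an all-genus equivalence was recently obtained by Xiong, Yu and Zhou \cite{XYZ} through topological recursion.

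Our starting point is the idea of Liu, Qu and Zhang \cite{LQZ} for Frobenius manifolds with non-flat unity. They adjoin to the Principal Hierarchy the additional flows generated by the unity $e$ and its derivatives $\nabla_e^pe$, which restores the spatial translation and allows the Virasoro symmetries to act on the tau function. Their two examples are related to Hodge integrals and to the conifold, but the general question above is not treated there. We assemble the fields $\nabla_e^pe$ into one vector, the vacuum, and use it to define free energies on the jet space of the almost dual. We then show that almost duality is a change of the loop variable. It keeps the polarization and the vacuum, and it turns the Virasoro operator $L_0$ into the string operator. The Virasoro constraints then supply the missing $R$-matrix.

The main result is Theorem \ref{main}, which answers the question for every semisimple Frobenius manifold. Without semisimplicity, Theorem \ref{vir} shows that almost duality in all genera is equivalent to the Virasoro conjecture, and Theorem \ref{local} interprets it through a local Calabi--Yau variety. The changes of variable that we use go back, for the point, to \cite{Al,YZ}. They reflect the fact that the topological recursion \cite{EO} depends on the function $x$ only through its local involutions. A genus zero relation between the canonical bundle and the second structure connection is due to Iritani, Mann and Mignon \cite{IMM}.

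In Sect.\,2 we realize almost duality on the loop space. In Sect.\,3 we define the free energies, and in Sect.\,4 we prove the main theorem. Sect.\,5 deals with arbitrary projective varieties, Sect.\,6 with two classes of Calabi--Yau threefolds, and Sect.\,7 contains closing remarks.

\section{The almost dual of a generalized Frobenius manifold}

In this section we fix the notation and describe almost duality as a change of the loop variable.

\begin{defn}
A \emph{Frobenius structure} on a complex manifold $M$ consists of a flat metric $\eta$, with Levi-Civita connection $\nabla$, and a commutative associative product with unity $e$, such that the tensors $c(a,b,a')=\eta(a\cdot b,a')$ and $\nabla c$ are symmetric. It is a \emph{generalized Frobenius manifold} of charge $d$ if there is a vector field $E$ with $\nabla\nabla E=0$, $\mathcal L_E(\cdot)=\cdot$ and $\mathcal L_E\eta=(2-d)\eta$. We allow $e$ to be flat or non-flat.
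\end{defn}

Given a Frobenius structure, let $C_a$ be the operator of multiplication by $a$, and put
\[
\cH=TM((z)),\quad \cH_+=TM[[z]],\quad \cH_-=z^{-1}TM[z^{-1}],
\]
\[
\omega(f_1,f_2)=\Res_{z=0}\eta(f_1(-z),f_2(z))\,\dd z,\qquad D_a=\nabla_a-z^{-1}C_a .
\]
The connection $D$ is flat and preserves the symplectic form $\omega$.

By \cite[Sect.\,3]{LQZ} the vector fields $\xi_{-p}=\nabla_e^pe$, $p\ge0$, which generate additional flows of the Principal Hierarchy, satisfy $\nabla_a\xi_{-p}=a\cdot\xi_{-p-1}$. The proof of this relation does not use $E$. In other words, the \emph{vacuum} $\vac=\sum_{p\ge0}\xi_{-p}z^p$ (cf.\ \cite{Te,GZ}) satisfies
\begin{equation}\label{vac}
D_a\vac=-z^{-1}a .
\end{equation}
Since $D_e$ is injective on $\cH_+$, this equation characterizes $\vac$.

Now let $M$ be a generalized Frobenius manifold, $\cU=C_E$ and $\mu=\frac{2-d}2-\nabla E$. Then $\cU$ is symmetric, $\mu$ is skew, and \cite[Sect.\,6]{LQZ}
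\begin{equation}\label{dU}
\nabla_a\cU=C_a+[C_a,\mu].
\end{equation}
Introduce the operators
\begin{equation}\label{X}
\cX=z^2\p_z+z\left(\mu+\tfrac12\right)+\cU,\qquad \ell=z^{-1}\cX .
\end{equation}
Then $[z^{-1},\cX]=1$. The operator $\ell$ is skew with respect to $\omega$, and it commutes with $D$ by \eqref{dU}. Explicitly,
\begin{equation}\label{ell}
\ell(z^ka)=z^{k-1}\cU a+z^k\left(k+\tfrac12+\mu\right)a .
\end{equation}

On the open set where $\cU$ is invertible, the \emph{almost dual} $M^*$ is defined by
\[
\eta^*(a,b)=\eta(\cU^{-1}a,b),\qquad a\star b=\cU^{-1}(a\cdot b).
\]
Its unity is $E$. We mark the objects attached to $M^*$ by a star and denote its loop variable by $w$. By \eqref{ell}, $\ell$ maps $z^k\cH_+$ bijectively onto $z^{k-1}\cH_+$. So we can define
\begin{equation}\label{Phi}
\Phi\colon\cH^*\to\cH,\qquad \Phi(w^ka)=\ell^{-k-1}(z^{-1}a),
\end{equation}
and we have $\Phi\circ w^{-1}=\ell\circ\Phi$.

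\begin{prop}\label{loop}
\begin{enumerate}
\item[(i)] $\Phi$ is symplectic, $\Phi(w^k\cH^*_+)=z^k\cH_+$ and $\Phi(\cH_-^*)=\cH_-$.
\item[(ii)] $M^*$ is a Frobenius structure, and $\Phi\circ D^*=D\circ\Phi$.
\item[(iii)] $\nabla^*_aE=\frac{1-d}2a$, $\ \vac^*=\bigl(1-\frac{1-d}2w\bigr)^{-1}E$, and $\Phi\vac^*=\vac$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{ell}, $\Phi(w^ka)=z^k\cU^{-k-1}a+O(z^{k+1})$ and $\ell\cH_-\subset\cH_-$. This gives the last two claims of (i). Since $\ell$ is skew,
\[
\omega\bigl(\Phi(w^ja),\Phi(w^kb)\bigr)=(-1)^{j+1}\omega\bigl(z^{-1}a,\ \ell^{-j-k-2}(z^{-1}b)\bigr).
\]
The second argument lies in $\cH_-$ if $j+k\le-2$ and in $z\cH_+$ if $j+k\ge0$, so the result is zero in both cases. For $j+k=-1$ it equals $(-1)^j\eta^*(a,b)$. This proves (i).

The operator $\Phi^{-1}D_a\Phi$ commutes with $w$, so it suffices to evaluate it on $w^{-1}b$. By \eqref{ell},
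\[
D_a(z^{-1}b)=z^{-1}\nabla_ab-z^{-2}a\cdot b
=z^{-1}\Bigl(\nabla_ab+\bigl(\mu-\tfrac12\bigr)(a\star b)\Bigr)-\ell\bigl(z^{-1}a\star b\bigr).
\]
Hence $\Phi^{-1}D_a\Phi=\nabla_a^*-w^{-1}a\star{}$, where
\begin{equation}\label{LC}
\nabla^*_ab=\nabla_ab+\bigl(\mu-\tfrac12\bigr)(a\star b).
\end{equation}
The connection $\nabla^*$ is torsion free, and it preserves $\eta^*$ by (i). The flatness of $D$ shows that $\nabla^*$ is flat and that $\nabla^*c^*$ is symmetric. This proves (ii).

Formula \eqref{LC} gives $\nabla^*E$, and hence $\vac^*$. Since $\Phi(w^{-1}a)=z^{-1}a$, the vector $\Phi\vac^*$ satisfies \eqref{vac}, so it equals $\vac$.
\end{proof}

\section{Free energies on the jet space}

In this section we attach free energies to any semisimple Frobenius structure equipped with an $R$-matrix.

Let $\cA_{\rm WK}=\exp\sum_g\hbar^{g-1}\bar F_g^{\rm WK}$ be the product of $n$ copies of the Witten--Kontsevich tau function, written in the dilaton shifted variable $q=\sum q_kz^k\in\C^n[[z]]$. We regard it as a formal function along the set $\{q_0=0,\ q_1^i\ne0\}$. On this set $\bar F_1^{\rm WK}=-\frac1{24}\sum_i\log q_1^i$ up to a constant, and $\bar F_0^{\rm WK}$ vanishes together with its first and second derivatives.

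For $2g-2+m>0$, the derivative of $\bar F_g^{\rm WK}$ with respect to $q^i_{k_1},\dots,q^i_{k_m}$ is, for each copy $i$, a polynomial in $1/q_1^i,q_2^i,q_3^i,\dots$. It vanishes if $\sum k_j>3g-3+m$. If $q_k^i$ is given degree $1$ and weight $k$, then it has
\begin{equation}\label{weight}
\text{degree }\ 2-2g-m\qquad\text{and weight }\ g-1-\textstyle\sum_jk_j .
\end{equation}

Let $A$ be a symplectic isomorphism of loop spaces which respects the filtrations by powers of the loop variable. It acts on such functions by Givental's formula \cite{Gi2,CI}
\begin{equation}\label{quant}
(\hat A\cA)(q)=\bigl(\rme^{\frac\hbar2P_A}\cA\bigr)(A^{-1}q).
\end{equation}
Here $P_A$ is the second order operator with constant coefficients which measures the difference between the Lagrangian complements $A^{-1}\cH_-$ and $\cH_-$. The logarithm of \eqref{quant} is a sum over connected stable graphs, finite in each genus. Since differences of complements add, $\widehat{AA'}=\hat A\hat A'$. If $A$ preserves $\cH_-$, then $P_A=0$.

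Consider a semisimple Frobenius structure with canonical coordinates $u_1,\dots,u_n$, and put $u=\mathrm{diag}(u_i)$. An \emph{$R$-matrix} is a symplectic power series $R(z)\in\mathrm{Hom}(\C^n,TM)[[z]]$ such that
\[
D\circ R=R\circ(\dd-z^{-1}\dd u).
\]
The columns of $R(0)$ are normalized idempotents. Any two $R$-matrices differ on the right by a constant diagonal factor
\begin{equation}\label{amb}
\pm\exp\sum_{k\ge1}b_kz^{2k-1},\qquad b_k=\mathrm{diag}(b_{k,1},\dots,b_{k,n}),
\end{equation}
see \cite{Gi1}. The signs play no role below and we ignore them.

Let $q\in z\cH_+$ with $q_1$ invertible. For $g\ge2$ let $\bar F_g^R(q)$ be the coefficient of $\hbar^{g-1}$ in $\log\hat R\cA_{\rm WK}$. As in \cite{Gi1}, put
\begin{equation}\label{F1}
\bar F_1^R(q)=-\frac1{24}\sum_i\log(R^{-1}q)^i_1+\frac12\int\sum_ir_i\,\dd u_i,
\end{equation}
where $(R(0)^{-1}R(z))_{ii}=1+r_iz+O(z^2)$. This function is defined up to a constant.

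Along a curve $v(x)$ in $M$ with $v_x$ invertible, the operator $D_x=\nabla_x-z^{-1}C_{v_x}$ is a bijection $z\cH_+\to\cH_+$.

\begin{defn}\label{Fg}
The \emph{free energies} of $R$ are the functions on the jet space
\[
F_g^R(v,v_x,v_{xx},\dots)=\bar F_g^R\bigl(D_x^{-1}\vac\bigr),\qquad g\ge1 .
\]
\end{defn}

The vector $q=D_x^{-1}\vac$ has $q_1=-v_x^{-1}$. For $k\ge2$, its coefficient $q_k$ is an invertible linear function of $\p_x^kv$ plus terms in lower derivatives. So every $q\in z\cH_+$ with $q_1$ invertible comes from a jet.

For flat unity Definition \ref{Fg} is the usual jet representation of the descendant potentials \cite{Gi2,BPS}. Indeed, the genus $g$ descendant potential at $\tilde q$ equals $\bar F_g^R(q)$ with $q=[S_v\tilde q]_+$, where $S_v$ is the fundamental solution and $v$ is chosen so that $q_0=0$. Differentiating along the time $x$ of the unity gives $D_xq=e$. For non-flat unity, $x$ is the time of the additional flow of \cite{LQZ}, and $\vac$ takes the place of $e$.

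A generalized Frobenius manifold has a distinguished $R$-matrix wherever the eigenvalues $u_i$ of $\cU$ are distinct. It is called \emph{homogeneous}, and it is determined by
\begin{equation}\label{hom}
\cX\circ R=R\circ(\cX_0+u),\qquad \cX_0=z^2\p_z+\tfrac12z .
\end{equation}
Its construction \cite{Gi1} uses only the flatness of $D$, the identity \eqref{dU} and the skew-symmetry of $\mu$, so it does not need a flat unity. When the unity is flat, its free energies are those of Dubrovin and Zhang \cite{DZ}.

We need to know how the free energies depend on the constants \eqref{amb}. For $f=\sum f_kz^k$ let
\[
y[f](s)=\sum_kf_k\frac{s^{k-1/2}}{\Gamma(k+\frac12)}
\]
be its Borel transform.

\begin{lem}\label{vary}
Let $R'=R\exp\sum_{k\ge g}b_kz^{2k-1}$. If $g=1$, then $\bar F_1^{R'}-\bar F_1^R=\frac12\sum_ib_{1,i}u_i$ up to a constant. If $g\ge2$, then
\[
\bar F_g^{R'}(q)-\bar F_g^R(q)=c_g\sum_ib_{g,i}\Res_{s=0}y[(R^{-1}q)^i]^{2-2g}\,\dd s,
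\]
where $c_g\ne0$ depends only on $g$.
\end{lem}

\begin{proof}
The case $g=1$ follows from \eqref{F1}. Let $g\ge2$. By \cite{FP,Gi2}, the quantization of $\exp(bz^{2k-1})$ inserts the class $\exp\bigl(b\frac{(2k)!}{B_{2k}}\mathrm{ch}_{2k-1}\bigr)$ of the Hodge bundle into the Witten--Kontsevich integrals. The class $\mathrm{ch}_{2k-1}$ vanishes in genus less than $k$. In genus $k$ it is a nonzero multiple of $\lambda_k\lambda_{k-1}$, and its square is zero. A stable graph of genus $g$ without legs which has a vertex of genus $g$ has no edges. So only the one-vertex graphs change.

For $k_j\ge1$ with $\sum(k_j-1)=g-2$ we have \cite{GP,Gi2}
\[
\int_{\overline{\mathcal M}_{g,m}}\lambda_g\lambda_{g-1}\prod_j\psi_j^{k_j}=c_g'\,\frac{(2g-3+m)!}{\prod_j(2k_j-1)!!},\qquad c_g'\neq0 .
\]
Summing over $m$ by the binomial series, we find that the generating function of these integrals at $f\in z\C[[z]]$ is a nonzero multiple of the coefficient of $s^{g-2}$ in $\bigl(\sum_kf_ks^{k-1}/(2k-1)!!\bigr)^{2-2g}$. After the substitution $s\mapsto2s$ this is a nonzero multiple of $\Res y[f]^{2-2g}\dd s$.
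\end{proof}

\section{Almost duality in all genera}

We first compute one element of the Virasoro group. Let $B_j(\beta)$ be the Bernoulli polynomials, and let
\[
\gamma(\nu;\beta)=\exp\sum_{j\ge1}\frac{(-1)^{j+1}B_{j+1}(\beta)}{j(j+1)\nu^j}
\]
be the Stirling series of $\Gamma(\nu+\beta)/(\sqrt{2\pi}\,\nu^{\nu+\beta-1/2}\rme^{-\nu})$. It satisfies
\begin{equation}\label{gamma}
\begin{gathered}
\gamma(\nu;\beta+1)=(1+\beta/\nu)\gamma(\nu;\beta),\qquad \gamma(\nu;\beta)\gamma(-\nu;1-\beta)=1,\\
\gamma(2\nu;2\beta)=\gamma(\nu;\beta)\gamma(\nu;\beta+\tfrac12).
\end{gathered}
\end{equation}
Define numbers $a_m$ by $\exp\bigl(\sum_{m\ge1}a_ms^{m+1}\p_s\bigr)s=\rme^s-1$, so that $a_1=\frac12$ and $a_2=-\frac1{12}$. For any operator $\cX$ with $[z^{-1},\cX]=1$ put
\[
\ell_m(\cX)=z^{-1}\cX^{m+1},\qquad \sV_h(\cX)=\exp\sum_{m\ge1}a_mh^m\ell_m(\cX).
\]

\begin{lem}\label{V}
\begin{enumerate}
\item[(i)] $\sV_h(\cX)\circ z^{-1}(1+h\cX)=z^{-1}\circ\sV_h(\cX)$.
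\item[(ii)] With $\nu=1/(hz)$, we have $\sV_h(z^2\p_z)\,z^\alpha=z^\alpha\,\gamma(\nu;-\alpha)/\gamma(\nu;0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Under the map $z^\alpha\mapsto s^{\alpha-1}\dd s/\Gamma(\alpha)$, the operators $z^{-1}$ and $z^2\p_z$ become $\p_s$ and multiplication by $s$. Then $\ell_m$ becomes the Lie derivative of $1$-forms along $s^{m+1}\p_s$. Hence $\sV_h$ is the pull-back by $\varphi(s)=(\rme^{hs}-1)/h$.

As $\varphi'=1+h\varphi$, identity (i) holds in this representation. The representation of the Weyl algebra is faithful, so (i) holds in general.

The inverse of the above map is the Laplace transform. For $\mathrm{Re}\,\alpha>0$,
\[
\int_0^\infty\rme^{-s/z}\,\frac{\varphi^{\alpha-1}\dd\varphi}{\Gamma(\alpha)}
=\int_0^\infty(1+h\varphi)^{-\nu}\frac{\varphi^{\alpha-1}\dd\varphi}{\Gamma(\alpha)}
=z^\alpha\,\frac{\nu^\alpha\Gamma(\nu-\alpha)}{\Gamma(\nu)} .
\]
Watson's lemma gives (ii) for these $\alpha$. After division by $z^\alpha$, the coefficients of both sides of (ii) are polynomials in $\alpha$, so it holds for all $\alpha$.
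\end{proof}

\begin{thm}\label{main}
Let $M$ be a semisimple generalized Frobenius manifold, and consider a domain on which $u_1,\dots,u_n$ are distinct and nonzero. Let $R$ be the homogeneous $R$-matrix, and write $R(z)^{-1}=\sum_{k\ge0}\bar R_kz^k$. Then the formula
\begin{equation}\label{Rstar}
R^*(w)^{-1}=\sum_{k\ge0}w^k\,\frac{\gamma(1/w;\frac12-k)}{\gamma(1/w;0)}\;u^{k-\frac12}\,\bar R_k
\end{equation}
defines an $R$-matrix of the almost dual $M^*$, and
\[
F_g^{R^*}=F_g^R\qquad\text{for all } g\ge1
\]
as functions on the jet space (up to a constant for $g=1$). No other $R$-matrix of $M^*$ has this property.
\end{thm}

\begin{proof}
Define $J\colon\C^n((z))\to\C^n((w))$ componentwise by
\[
J(z^k)=u_i^{k+\frac12}\,w^k\,\frac{\gamma(1/w;-k-\frac12)}{\gamma(1/w;0)} .
\]
Since $\cX_0=z^{-1/2}(z^2\p_z)z^{1/2}$, Lemma \ref{V} shows that $J$ is the scaling $z^k\mapsto u_i^{k+1/2}z^k$ followed by $\sV_1(\cX_0)$, with $z$ renamed $w$. The operators $\ell_m(\cX_0)$ are skew and raise the order in $z$ by $m$. So $J$ is symplectic and respects the filtrations. On the Borel transforms $y\,\dd s$ it is the pull-back by
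\begin{equation}\label{pull}
s=u_i(\rme^\sigma-1).
\end{equation}
By \eqref{gamma} we have $u_iJ(z^{k-1})=(w^{-1}-k-\frac12)J(z^k)$. This gives
\begin{equation}\label{Jrel}
J\circ z^{-1}(\cX_0+u)=w^{-1}\circ J,\qquad J\circ(\dd-z^{-1}\dd u)=(\dd-w^{-1}\dd\log u)\circ J .
\end{equation}

Consider the symplectic map $JR^{-1}\Phi$. By \eqref{Phi}, \eqref{hom} and \eqref{Jrel} it commutes with $w^{-1}$, so it is the multiplication by a power series in $w$. Evaluating it on $w^{-1}a$, we find that this series is \eqref{Rstar}. By Proposition \ref{loop} and \eqref{Jrel} it intertwines $D^*$ with $\dd-w^{-1}\dd\log u$. The functions $\log u_i$ are canonical coordinates of $M^*$. Hence $R^*$ is an $R$-matrix of $M^*$, and
\begin{equation}\label{factor}
R^*=\Phi^{-1}RJ^{-1}.
\end{equation}

The quantized operators $\ell_m(\cX_0)$, $m\ge1$, annihilate $\cA_{\rm WK}$; these are the Virasoro constraints of the point. By \eqref{weight}, the scaling changes only $\bar F_1^{\rm WK}$, by a constant. Thus $\hat J^{-1}\cA_{\rm WK}$ equals $\cA_{\rm WK}$ up to a factor independent of $q$ and $\hbar$. Since $\Phi$ preserves $\cH_-$, it follows from \eqref{quant} and \eqref{factor} that
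\begin{equation}\label{anc}
\bar F_g^{R^*}(q^*)=\bar F_g^R(\Phi q^*),\qquad g\ge2 .
\end{equation}

For $g=1$ we use \eqref{F1}. By \eqref{factor}, $(R^{*-1}q^*)^i_1=u_i^{3/2}(R^{-1}\Phi q^*)^i_1$. So the first sum in \eqref{F1} changes by $-\frac1{16}\sum\log u_i$. From \eqref{Rstar} and $\gamma(1/w;\frac12)/\gamma(1/w;0)=1-\frac w8+O(w^2)$ we get $r_i^*=\frac18+u_ir_i$. So the integral in \eqref{F1} changes by $+\frac1{16}\sum\log u_i$. Therefore \eqref{anc} also holds for $g=1$, up to a constant.

By Proposition \ref{loop}, $\Phi\bigl((D_x^*)^{-1}\vac^*\bigr)=D_x^{-1}\vac$ for every jet. Together with \eqref{anc} this gives $F_g^{R^*}=F_g^R$.

Finally, suppose that another $R$-matrix of $M^*$ has the same free energies. It differs from $R^*$ by a factor \eqref{amb}. Let $g$ be the least index with $b_g\ne0$. Every $q^*\in w\cH_+^*$ with $q_1^*$ invertible comes from a jet, so the difference computed in Lemma \ref{vary} is constant. For $g=1$ this is impossible because the $\log u_i$ are coordinates. For $g\ge2$ it is impossible because the residues are non-constant functions of independent sets of variables.
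\end{proof}

Let us restate the theorem in terms of integrable hierarchies. Call a vector field $Y$ \emph{admissible} if $\nabla_aY=a\cdot Y'$ for some vector field $Y'$. It defines the flow $\p_Yv=Y\cdot v_x$. All flows of the Principal Hierarchy, including the additional ones of \cite{LQZ}, are of this form. The tau structure is given by $\dd\Omega_{Y_1Y_2}=\eta(Y_1\cdot Y_2,-)$. The topological deformation is determined by the two-point functions
\[
\hat\Omega_{Y_1Y_2}=\Omega_{Y_1Y_2}+\sum_{g\ge1}\hbar^g\,\p_{Y_1}\p_{Y_2}F_g .
\]

\begin{cor}\label{hier}
The map $Y\mapsto Y^*=E\cdot Y$ is a bijection between the admissible fields of $M$ and those of $M^*$. It preserves the flows and, up to integration constants, the two-point functions $\hat\Omega$ defined by $R$ and by $R^*$.
\end{cor}

\begin{proof}
From \eqref{dU} and \eqref{LC} we obtain $\nabla^*_a(\cU Y)=\cU\nabla_aY+a\cdot(\mu+\frac12)Y$, which proves the first claim. Moreover $Y^*\star v_x=Y\cdot v_x$ and $\eta^*(Y_1^*\star Y_2^*,-)=\eta(Y_1\cdot Y_2,-)$. Now apply Theorem \ref{main}.
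\end{proof}

\section{Almost duality and the Virasoro constraints}

In this section we drop semisimplicity. Let $X$ be a smooth projective variety of dimension $d$, and let $H=H^*(X,\C)$ be its full cohomology, with the usual sign rules. Let $\mu$ act on $H^{p,p'}$ as $p-\frac d2$, and let $\rho$ be the multiplication by $c_1(X)$. Define $\cX$ by \eqref{X} with $\rho$ in place of $\cU$, and put $\ell_m=\ell_m(\cX)$.

Let $\cD_X$ be the total descendant potential in the dilaton shifted variable $q$. The Virasoro conjecture \cite{Ge,Gi2} states that $L_m\cD_X=0$ for $m\ge-1$, where $L_m$ is the quantization of $\ell_m$, corrected by a constant for $m=0$. The $L_m$ satisfy the Virasoro commutation relations, and the cases $m=-1,0$ are known \cite{Ge}.

We take the almost dual with respect to the Euler vector field $E+\lambda e$, and we expand in $h=1/\lambda$. Thus we work on $H[z,z^{-1}][[h]]$, write $z$ for both loop variables, put $\nu=\lambda/z$, and replace \eqref{Phi} by
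\[
\Phi_h(z^ka)=W^{-k-1}(z^{-1}a),\qquad W=z^{-1}(1+h\cX).
\]
The proof of Proposition \ref{loop}(i) shows that $\Phi_h$ preserves both $\cH_+$ and $\cH_-$. It also shows that $\Phi_h$ is symplectic when its source carries the pairing $\int_X(1+h\rho)^{-1}a\,b$.

All symplectic maps in this section are equal to the identity modulo $h$, and each of their coefficients in $h$ shifts the degree in $z$ by a bounded amount. So they act projectively on potentials, by exponentials of quantized quadratic Hamiltonians \cite{Gi2,CG}. Below $c$ denotes a nonzero factor independent of $q$.

\begin{lem}\label{Delta}
The map $\Delta=\sV_h(\cX)\,\Phi_h$ commutes with $z$. If $\mu a=ma$, then
\begin{equation}\label{Deltaf}
\Delta a=\frac{\gamma(\nu;\frac12-m-\rho/z)}{\gamma(\nu;0)}\,a .
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from $\Phi_h\circ z^{-1}=W\circ\Phi_h$ and Lemma \ref{V}(i). Hence $\Delta a=z\,\sV_h(\cX)(z^{-1}a)$. Since $[\mu,\rho]=\rho$, we have $z^{-\mu}\rho z^\mu=\rho/z$, and so $\cX=Z^{-1}(z^2\p_z)Z$ with $Z=z^\rho z^{\mu+1/2}$. Now $Z(z^{-1}a)=z^\alpha a$ with $\alpha=m-\frac12+\rho$. Apply Lemma \ref{V}(ii), and then $Z^{-1}$, which turns $\rho$ into $\rho/z$.
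\end{proof}

\begin{defn}
The \emph{almost dual potential} of $X$ is $\cD_X^*=\hat\Delta^{-1}\cD_X$, the Givental transform of $\cD_X$ by the inverse of the loop \eqref{Deltaf}.
\end{defn}

\begin{rmk}
The name is justified by the genus zero part. The Virasoro constraints hold in genus zero \cite{LT}, so $\sV_h(\cX)$ preserves Givental's cone $\mathcal L$ of $X$. Hence the cone of $\cD_X^*$ is $\Phi_h^{-1}\mathcal L$. The tangent spaces of $\mathcal L$ are $S_t^{-1}\cH_+$, where the fundamental solution $S_t$ conjugates $\cX$ into the operator \eqref{X} at the point $t$. Let $\Phi_{h,t}$ be defined as $\Phi_h$ but with the latter operator. Then $S_t^*=\Phi_{h,t}^{-1}S_t\Phi_h$ commutes with $z$ and preserves $\cH_-$, and the tangent spaces of the new cone are $S_t^{*-1}\cH_+$. By the computation in Proposition \ref{loop}(ii), $S_t^*$ is a fundamental solution for the almost dual structure with unity $e+hE$.
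\end{rmk}

\begin{thm}\label{vir}
The Virasoro conjecture holds for $X$ if and only if
\begin{equation}\label{dual}
\cD_X^*(q)=c\,\cD_X(\Phi_hq).
\end{equation}
\end{thm}

\begin{proof}
We have $\Delta^{-1}=\Phi_h^{-1}\sV_h^{-1}$, and $\hat\Phi_h^{-1}$ acts by the substitution $q\mapsto\Phi_hq$. So \eqref{dual} is equivalent to
\[
\exp\Bigl(\pm\sum_{m\ge1}a_mh^mL_m\Bigr)\cD_X=c\,\cD_X,
\]
where the sign depends only on the convention for quantization. This follows from the Virasoro constraints.

Conversely, since $a_1$ and $a_2$ are nonzero, the coefficients of $h$ and $h^2$ show that $L_m\cD_X=\kappa_m\cD_X$ for $m=1,2$, with $\kappa_m$ independent of $q$. As $L_0\cD_X=0$ and $L_m$ is a multiple of $[L_0,L_m]$, we get $\kappa_m=0$. The operators $L_1$ and $L_2$ generate all $L_m$ with $m\ge1$.
\end{proof}

So \eqref{dual} holds when the quantum cohomology of $X$ is semisimple \cite{Gi2,Te}, and when $X$ is a curve \cite{OP}. According to the preprint \cite{OAI}, the Virasoro conjecture, and with it \eqref{dual}, also holds for complete intersections in projective space.

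We now give a geometric meaning to $\cD_X^*$. Let $Y_X$ be the total space of the bundle $\bigoplus_jL_j$, with the fibrewise $\C^*$-action of weights $k_j$, given by
\[
\begin{array}{lll}
K_X\oplus\mathcal O,&(k_j)=(1,-1),&\text{if $d$ is odd},\\[2pt]
K_X^{2}\oplus K_X^{-1}\oplus\mathcal O,&(k_j)=(2,-1,-1),&\text{if $d$ is even}.
\end{array}
\]
Its canonical bundle is equivariantly trivial. Let $\cD_{Y_X}$ be the potential of $X$ twisted by the inverse Chern polynomials of the $R\pi_*f^*L_j$, evaluated at $1/(k_j\lambda)$. This is the equivariant potential of $Y_X$, with $\hbar$ and the Novikov variables rescaled by monomials in the $k_j\lambda$. The quantum Riemann--Roch theorem \cite{CG} reads
\begin{equation}\label{QRR}
\cD_{Y_X}=c\,\hat G^{-1}\cD_X,\qquad G=\prod_j\gamma\bigl(k_j\nu;\,c_1(L_j)/z\bigr).
\end{equation}
The second order operator contained in $\hat G^{-1}$ involves in general infinitely many independent vector fields. Almost duality removes all but finitely many of them.

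\begin{thm}\label{local}
Suppose that $X$ satisfies the Virasoro conjecture. Then $N=G^{-1}\Delta$ is a rational function of $z$, regular and invertible at $z=0$, and
\[
\cD_{Y_X}(q)=c\,\Bigl(\rme^{\frac\hbar2P_N}(\cD_X\circ\Phi_h)\Bigr)(N^{-1}q),
\]
where $P_N$ is a quadratic form in finitely many constant vector fields.
\end{thm}

\begin{proof}
By \eqref{gamma}, for $\mu a=ma$ we have
\begin{equation}\label{N}
Na=\frac{\gamma(\nu;\frac12-m-\rho/z)}{\gamma(\nu;-\rho/z)}\,a\quad\text{or}\quad
Na=(1-h\rho)\frac{\gamma(\nu;\frac12-m-\rho/z)}{\gamma(\nu;\frac12-\rho/z)}\,a,
\end{equation}
according as $d$ is odd or even. In both cases the second arguments of $\gamma$ differ by an integer. So each ratio is a finite product of factors $(1-h\rho+jhz)^{\pm1}$ with $j\in\frac12\mathbb Z$. This proves the first claim.

By \eqref{QRR} and Theorem \ref{vir}, $\cD_{Y_X}=c\,\hat N(\cD_X\circ\Phi_h)$, and we apply \eqref{quant}. The symbol of $P_N$ is
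\[
\frac{\eta_1^{-1}-\bigl(N(z)^{-1}\otimes N(z')^{-1}\bigr)\eta_2^{-1}}{z+z'},
\]
where $\eta_1$ and $\eta_2$ are the pairings on the source and the target of $N$. The numerator vanishes at $z'=-z$. If $\delta(z)$ is a common denominator of $N(z)^{-1}$, the symbol is therefore a polynomial in $z,z'$ divided by $\delta(z)\delta(z')$. So it has finite rank.
\end{proof}

When $X$ is a point we have $N=1$, and we recover the result of \cite{Al,YZ}.

\section{Two examples}

In this section we apply the above results to two classes of Calabi--Yau threefolds.

\begin{ex}
Let $C$ be a smooth projective curve of any genus, possibly with orbifold points. In the orbifold case we assume that $C$ is effective, we let $H$ be its Chen--Ruan cohomology, and we include the age in $\mu$. Then $Y_C=T^*C\times\C$, which is not toric if $C$ has positive genus or at least three orbifold points. The Virasoro constraints for $C$ are proved in \cite{OP} for ordinary curves and in \cite{HJ} for orbifold curves.

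\begin{thm}\label{curve}
In all genera and for all descendant insertions,
\[
\cD_{T^*C\times\C}(q)=c\,\cD_C\bigl(\Phi_h(1+h\rho)q\bigr).
\]
\end{thm}

\begin{proof}
Lemma \ref{Delta}, and the deduction of \eqref{dual} from the Virasoro constraints, apply to orbifolds without change. By \cite{Ts}, formula \eqref{QRR} remains valid if on each sector we add the age of $L_j$ to the second argument of $\gamma$. On a twisted sector of age $f$ we have $m=f-\frac12$ and $\rho=0$, while $K_C$ has age $1-f=\frac12-m$. So $G=\Delta$ there.

On the untwisted sector $m=\pm\frac12$. By \eqref{N}, $Na=a$ for $m=\frac12$, in which case $\rho a=0$, and $Na=(1-h\rho)a$ for $m=-\frac12$. Thus $N=1-h\rho$ on all of $H$. It does not depend on $z$, so $P_N=0$, and $N^{-1}=1+h\rho$ because $\rho^2=0$.
\end{proof}

As a check take $C=\PP^1$, with point class $\mathsf p$, and $q=-z$. The right-hand side is then evaluated at the times
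\[
z-(1+h\cX)^{-1}z=h(z^2+2z\mathsf p)-h^2(2z^3+6z^2\mathsf p)+\cdots .
\]
In genus zero and degree two we have $\langle\tau_2(1)^2\rangle=\frac54$, $\langle\tau_2(1)\tau_1(\mathsf p)\rangle=-\frac34$, $\langle\tau_1(\mathsf p)^2\rangle=\frac12$, $\langle\tau_3(1)\rangle=-\frac34$ and $\langle\tau_2(\mathsf p)\rangle=\frac14$. The total is $h^2/8$, which is the multiple cover contribution in degree two.
\end{ex}

\begin{ex}
Let $S$ be the minimal resolution of a singularity $\C^2/\Gamma$ of type $D$ or $E$, with the $\C^*$-action induced by the dilations of $\C^2$. Let $Y=S\times\C$, with the weight on $\C$ chosen so that $K_Y$ is equivariantly trivial. We identify curve classes with elements of the root lattice, and we absorb the divisor parameters into the Novikov variables $Q^\alpha$. Let $M_\Gamma$ be the Frobenius manifold of the extended affine Weyl group attached to the trivalent node \cite{DZ98}. It is semisimple, it has flat unity and charge $1$, and it is the quantum cohomology of an orbifold projective line \cite{Ro}. We use the following known facts.

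\begin{enumerate}
\item[(a)] For a suitable value of the equivariant parameter and a suitable constant multiple of $\eta$, the quantum cohomology of $Y$ is the pull-back of $M_\Gamma^*$ by the quotient map $\pi$ to the orbit space \cite{BMS}. (That paper treats $S$; the factor $\C$ only rescales the metric.) The map $\pi$ is branched along the mirrors $Q^\alpha=1$, and their image is the discriminant $\det\cU=0$. We fix these normalizations.
\item[(b)] The primary potentials $F_g^Y$ of $Y$ in nonzero degree are given by \cite{BG,Ma}
\[
\sum_g\hbar^{g-1}F_g^Y=-\sum_{\alpha>0}\sum_{k\ge1}\frac{Q^{k\alpha}}{k\,\bigl(2\sin(k\sqrt\hbar/2)\bigr)^2},
\]
where $\alpha$ runs over the positive roots.
\item[(c)] For $n=1$ and $g\ge2$, the value of $\bar F_g^{\rm WK}$ at $q=-z\sum_{j\ge0}(-1)^j(2j+1)!!\,z^j$ is $\chi_g=-|B_{2g}|/(2g(2g-2))$, see \cite{KN,YZ}.
\end{enumerate}

\begin{thm}\label{ADE}
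The Gromov--Witten theory of $Y$ is given in all genera by the $R$-matrix \eqref{Rstar} of $M_\Gamma^*$. Hence, for every $g\ge1$, the genus $g$ descendant potential of $Y$ is the Dubrovin--Zhang free energy $F_g$ of $M_\Gamma$ evaluated on the genus zero solution of $Y$ (up to a constant for $g=1$).
\end{thm}

\begin{proof}
We fix the constants \eqref{amb} by comparing leading poles along the discriminant, in the spirit of the gap condition of \cite{HK}.

By \cite{Te}, the theory of $Y$ is given by an $R$-matrix $R^Y$ over the algebraic closure of the fraction field of the Novikov ring. The entries of $R^*$ are algebraic functions of $Q$, so they can be regarded as elements of this field. Hence $R^Y$ differs from $R^*$ by a factor \eqref{amb} with complex $b_{k,i}$. Suppose that this factor is nontrivial, and let $g$ be the least index with $b_g\ne0$.

The primary potential of $Y$ is the value of $\bar F_g^{R^Y}$ at $q^*=-wE$. Since $d=1$, we have $\vac^*=E$ and $\Phi(wE)=\ell^{-1}e$. By \eqref{anc} and Lemma \ref{vary},
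\begin{equation}\label{diff}
F_g^Y-\bar F_g^R(-\ell^{-1}e)=
\begin{cases}
\frac12\sum_jb_{1,j}\log u_j+\text{const},&g=1,\\[3pt]
c_g\sum_jb_{g,j}\Res_{\sigma=0}y_j(\sigma)^{2-2g}\dd\sigma,&g\ge2,
\end{cases}
\end{equation}
where $y_j$ is the Borel transform of the $j$-th component of $-JR^{-1}\ell^{-1}e$. By (b), this is an identity between algebraic functions of $Q$ (after differentiation if $g=1$). So it can be continued analytically.

Fix $i$. The flow of $e$ adds the same number to all $u_j$. So we can continue \eqref{diff} to a generic point of $\{u_i=0\}$ at which the $u_j$ are still distinct. There $R$ is regular, and $(R^{-1}e)^j=H_j+O(z)$ with $H_j\ne0$. The point lies on a mirror $p=0$, where $\rme^p=Q^\alpha$, and $u_i$ vanishes on the mirror to second order.

The cubic form of $M_\Gamma^*$ is $\sum_jH_j^2u_j^{-2}\dd u_j^3$. By (b), that of $Y$ has polar part $\dd p^3/p$. Comparing them we get
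\begin{equation}\label{up}
u_iH_i^2=p^2/8+O(p^3).
\end{equation}

We first examine the left-hand side of \eqref{diff}. Put $\mathsf q=-R^{-1}\ell^{-1}e$. The components $\mathsf q^j$ with $j\ne i$ are regular, and $\mathsf q^j_1\ne0$. By \eqref{hom} and \eqref{ell},
\[
\mathsf q^i_k=(-1)^kH_i\frac{(2k-1)!!}{2^{k-1}}\,u_i^{-k}\bigl(1+O(u_i)\bigr),\qquad k\ge1 .
\]
For $g=1$, formula \eqref{F1} gives $\bar F_1^R=\frac1{12}\log p$ plus a regular function. By (b), $F_1^Y$ has the same singularity. So $b_{1,i}=0$.

Let $g\ge2$, and consider the graph sum for $\bar F_g^R$. Its edges, and its vertices of type $j\ne i$, are regular. By \eqref{weight}, a vertex of type $i$ and genus $g'$ is $O(u_i^{1-g'})$. Therefore a pole of order $g-1$ in $u_i$ comes only from the graph with a single vertex, of type $i$, and no edges. By \eqref{weight}, (c) and \eqref{up}, its leading term is
\[
(H_i/u_i)^{2-2g}(2u_i)^{3-3g}\chi_g=\chi_g\,p^{2-2g}+O(p^{3-2g}).
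\]
By (b), $F_g^Y=-\frac{|B_{2g}|}{2g(2g-2)!}\sum_\alpha\mathrm{Li}_{3-2g}(Q^\alpha)$ up to a constant, and this has the same leading term. So the left-hand side of \eqref{diff} is $O(p^{3-2g})$.

We now examine the right-hand side. On Borel transforms, $z^{-1}(\cX_0+u_j)$ acts as $\p_s\circ(u_j+s)$. So by \eqref{pull},
\[
y_j(\sigma)=-\int_0^{u_j(\rme^\sigma-1)}y[(R^{-1}e)^j](s)\,\dd s .
\]
For $j\ne i$ the residue in \eqref{diff} is regular. For $j=i$ we have $y_i^2=\frac4\pi H_i^2u_i(\rme^\sigma-1)(1+O(u_i))$, and $\Res_{\sigma=0}(\rme^\sigma-1)^{1-g}\dd\sigma=(-1)^g$. So this residue has a pole of order exactly $2g-2$ in $p$. Hence $b_{g,i}=0$.

As $i$ was arbitrary, $b_g=0$, a contradiction. Thus $R^Y=R^*$, and the second claim follows from Theorem \ref{main}.
\end{proof}

By Corollary \ref{hier}, the Gromov--Witten theory of $Y$ is therefore governed by the Dubrovin--Zhang hierarchy of $M_\Gamma$, written in other dependent variables and another basis of flows.
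\end{ex}

\section{Conclusion}

We have shown that almost duality holds in all genera for every semisimple Frobenius manifold, and that for a projective variety it is equivalent to the Virasoro conjecture. The additional flows of \cite{LQZ} enter through the vacuum, which identifies the jet space descriptions of the two theories.

Two questions are left open. For non-flat unity we defined the free energies by Givental's formula, and we did not compare them with the solution of the loop equation of \cite{LQZ}. Also, for $\dim X\ge2$ the operator $P_N$ of Theorem \ref{local} is nonzero in general. It resembles the propagator of a holomorphic anomaly equation, and it would be of interest to make this analogy precise.

\end{document}
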